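# Polynomial controls and the degree of nonholonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that polynomial vector fields of degree at most $q$ in $n$ variables have degree of nonholonomy at most $(Cnq)^n$ at every point, where $C$ is an absolute constant. Earlier work gives $2^{n^2+O(n\log n)}q^n$, and there are examples exceeding $q^n$. The proof rests on a dimension count that holds for arbitrary smooth or holomorphic vector fields: polynomial controls of degree less than $n$ already sweep out a submanifold tangent to all the fields, whatever the step. The same count gives a multiplicity estimate for several non-commuting vector fields. It also gives a version of the Chow–Rashevskii theorem in which all controls are polynomials of degree at most $2n-1$.

## 1 Introduction

This paper asks how often one must differentiate, and how complicated a control must be, before a family of vector fields shows all the directions in which it can move. Let $X_1,\dots,X_m$ be vector fields on $\mathbb K^n$, where $\mathbb K=\mathbb R$ or $\mathbb C$. We treat three problems. In the first two, the coefficients are polynomials of degree at most $q\ge1$. In the third, they are only smooth.

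**(A)** *Degree of nonholonomy.* Find a number $N$, depending only on $n$ and $q$, such that at every point the Lie brackets of length at most $N$ span the same space as all the Lie brackets.

**(B)** *Order of vanishing.* Given a polynomial $f$, bound the length of the shortest iterated derivative $X_{i_1}\cdots X_{i_k}f$ that is nonzero at a given point, if there is one.

**(C)** *Steering.* For bracket-generating fields, bound the degree of the polynomial controls that are needed to reach every point near a given one.

Problem (A) is our main concern. A bound for it turns the Lie algebra rank condition into a finite test. It also bounds the Hölder exponent of the sub-Riemannian distance and the gain in Hörmander's subelliptic estimate. Writing $N(n,q)$ for the best possible value, we prove for $n\ge2$ that
$$
1+q+\dots+q^n\ \le\ N(n,q)\ \le\ (2n+1)^4\,\bigl(16(2n+1)q\bigr)^n .
\tag{1.1}
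$$
The lower bound comes from an example of a familiar kind. The upper bound is the new result.

The problem was raised by Risler [Ris96], who gave a bound in the plane. Dimension three was studied in [GJR98]. Gabrielov gave the first bound in every dimension, doubly exponential in $n$ [Gab95], and then improved it to $2^{2n^2+O(n\log n)}q^{2n}$ [Gab99, Theorem 5].

Gabrielov's argument has two stages. The first replaces the family by a single vector field and a single polynomial. The second bounds the multiplicity of that polynomial along a trajectory of that field. Binyamini [Bin16] sharpened the second stage: for a nonsingular trajectory of a field of degree $q$ and a polynomial of degree $p\ge n-1$, a finite multiplicity is at most
$$
2^{n+1}\bigl(p+(n-1)(q-1)\bigr)^n .
\tag{1.2}
$$
The first stage, however, produces a field of degree $2^{n-3}q$ and a polynomial of degree $2^{n-1}q$ in the bracket-generating case. Inserting these into (1.2) gives $2^{n^2+O(n\log n)}q^n$, which is the best bound for (A) that we know of. For quadratic fields, (1.1) lowers it from $2^{\Theta(n^2)}$ to $2^{O(n\log n)}$.

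Problem (B) reduces to (A) by adding a variable, and so inherits Gabrielov's bounds. It has also been approached through ascending chains of ideals [NY99, Cle24], which give doubly exponential bounds.

For (C), it is classical that polynomial controls of unrestricted degree suffice [GS90]. Lerario, Rizzi and Tiberio [LRT24] showed that in a Carnot group controls of bounded degree reach every point. Their degree comes from an approximation argument and depends on the group. We show that degree $2n-1$ is always enough.

All three results come from one observation. Constant controls sweep out a submanifold through the base point which, in general, is tangent to the fields only along the trajectories themselves. Now allow controls of degree $r$, and suppose that some field is still transverse to the submanifold they sweep out. Staying inside it then imposes $r+1$ independent conditions on the control. These conditions must all follow from the position of the endpoint, so the submanifold has dimension at least $r+1$. Once $r=n-1$ there is no room left for a transverse field.

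Raising a dimension until all fields become tangent is the idea of Krener's theorem [Kre74], and counting conditions on jets of controls goes back to Sussmann [Sus79]. Generic smooth controls are known to be nonsingular [Cor92, Son92]. What we need is a degree bound that depends on the dimension alone.

**Contributions and overview of the paper**

Our contribution is a reduction from a family of vector fields to a single field that leaves the degree in the space variables unchanged. Section 2 contains the dimension count behind it. Section 3 recalls Gabrielov's multiplicity formula and derives from it an estimate in which variables that enter linearly do not raise the exponent of $q$. Section 4 gives the results on Problems (A), (B) and (C). Section 5 extends the main bound to Noetherian coefficients, and Section 6 gives two applications. A factor of the form $(Cn)^n$ still separates the two sides of (1.1), and we comment on it in Section 7. The proofs are in Appendix A.

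## 2 Polynomial controls of low degree

In this section $X_1,\dots,X_m$ are smooth vector fields on a real manifold, or holomorphic vector fields on a complex manifold. The manifold has dimension $n$ and a base point $x_0$. Dimensions and ranks are taken over $\mathbb K$, and time is real.

### 2.1 Brackets, orders and trajectories

For a word $w=i_1\cdots i_k$ we write $|w|=k$ and $X_wf=X_{i_1}\cdots X_{i_k}f$. The empty word gives $f$ itself.

**Definition 2.1 (Degree of nonholonomy and order).** Let $L^k(x)$ be the span of the values at $x$ of the brackets
$$
[X_{i_1},[X_{i_2},\dots,[X_{i_{j-1}},X_{i_j}]\dots]],\qquad 1\le j\le k,
$$
and let $L(x)=\bigcup_kL^k(x)$. The *degree of nonholonomy* $N(x)$ is the least $k\ge1$ with $L^k(x)=L(x)$. The family is *bracket generating* at $x$ if $\dim L(x)=n$. The *order* of a function $f$ at $x$ is
$$
\operatorname{ord}_xf=\min\{|w| : X_wf(x)\ne0\},
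$$
with the value $\infty$ if there is no such word.

By the Jacobi identity, allowing all bracketings would give the same spaces $L^k(x)$.

**Definition 2.2 (Endpoint map in degree $r$).** Let $\mathcal P_r$ be the space of $\mathbb K^m$-valued polynomials in $t$ of degree at most $r$. For $u\in\mathcal P_r$, let $\gamma_u$ solve
$$
\dot\gamma_u(t)=\sum_{i=1}^m u_i(t)X_i(\gamma_u(t)),\qquad\gamma_u(0)=x_0 .
$$
Let $\mathcal U_r\subset\mathcal P_r$ be the open set of controls for which $\gamma_u$ exists on $[0,1]$. The *endpoint map* is $E_r(u)=\gamma_u(1)$, for $u\in\mathcal U_r$.

The map $E_r$ is smooth in the real case and holomorphic in the complex case.

**Lemma 2.3 (Derivatives along a trajectory).** *There are polynomials $c_{j,w}$, independent of the fields and of the function $g$, such that for $j\ge1$*
$$
\frac{d^j}{dt^j}\,g(\gamma_u)=\sum_{i=1}^m u_i^{(j-1)}\,X_ig(\gamma_u)+\sum_{2\le|w|\le j}c_{j,w}\bigl(u,\dots,u^{(j-2)}\bigr)\,X_wg(\gamma_u).
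\tag{2.1}
$$
*In particular, $g\circ\gamma_u$ vanishes at $t=0$ to order at least $\operatorname{ord}_{x_0}g$.*

### 2.2 The submanifold swept out by the controls

Suppose that $dE_r$ has constant rank $\rho$ near $u_0$. By the constant rank theorem, $u_0$ has a neighbourhood $W$ such that $S=E_r(W)$ is an embedded submanifold of dimension $\rho$ and $E_r:W\to S$ is a submersion. We call $S$ a *sheet of degree $r$* at $u_0$. The rank is lower semicontinuous and bounded, so the controls at which a sheet exists form an open dense subset of $\mathcal U_r$.

**Proposition 2.4 (Sheets are large or integral).** *Let $S$ be a sheet of degree $r$. If some $X_i$ fails to be tangent to $S$ at some point, then $\dim S\ge r+1$. Hence, if $r\ge n-1$, all the fields $X_i$ are tangent to $S$ everywhere.*

**Remark.** In the Heisenberg group, constant controls sweep out a plane that is not tangent to the horizontal distribution. So the first alternative does occur.

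**Corollary 2.5 (Degree $n-1$ is enough).**

1. *Let the fields and the function $f$ be holomorphic near $x_0$, with $\operatorname{ord}_{x_0}f<\infty$. Then there is $u\in\mathcal P_{n-1}$ such that $f\circ\gamma_u$ does not vanish identically near $t=0$.*
2. *Let the fields be smooth and bracket generating at every point. Then $E_{n-1}$ is a submersion on an open dense subset of $\mathcal U_{n-1}$.*

Neither statement involves the step or the degree of the fields.

## 3 Multiplicity along a trajectory

### 3.1 Gabrielov's formula

Let $\xi$ be a polynomial vector field on $\mathbb C^M$ and let $z_0\in\mathbb C^M$. Let $t$ be a coordinate with $t(z_0)=0$ and $\xi t=1$. Suppose that a polynomial $P$ has a zero of finite multiplicity $\mu\ge1$ at $z_0$ along the trajectory of $\xi$. Put
$$
P_\varepsilon=P+\varepsilon\,(b_0+b_1t+\dots+b_{M-1}t^{M-1}).
$$
Given affine functions $l_1,\dots,l_{M-1}$ that vanish at $z_0$, and integers $1\le k\le s\le M$, define a set by $s$ equations:
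$$
V_{k,s}(\varepsilon)=\{P_\varepsilon=\xi P_\varepsilon=\dots=\xi^{k-1}P_\varepsilon=l_1=\dots=l_{s-k}=0\}.
\tag{3.1}
$$

**Theorem 3.1 (Gabrielov).** *Choose the constants $b_j$, and then the functions $l_j$, generically. In a small ball about $z_0$, the following holds for all sufficiently small $\varepsilon\ne0$.*

- *The $s$ functions in (3.1) have independent differentials along $V_{k,s}(\varepsilon)$.*
- *For $s<M$, the critical points of $l_{s-k+1}$ on $V_{k,s}(\varepsilon)$ are isolated.*

*For $s<M$, let $\nu_{k,s}$ be the number of these critical points that tend to $z_0$ as $\varepsilon\to0$, counted with multiplicity. Let $\nu_{k,M}$ be the number of points of $V_{k,M}(\varepsilon)$ that tend to $z_0$. Then*
$$
\mu=\sum_{1\le k\le s\le M}(-1)^{M-s}\,\nu_{k,s}.
$$

This is [Gab99, Theorem 2], together with Lemma 1 and Proposition 2 of that paper, in the numbering of the arXiv version. It combines a formula for $\mu$ as a sum of Euler characteristics of Milnor fibres with Lê's theorem on generic hyperplane sections. The latter, including the smoothness of the sections, is also stated in [Bin16, Section 3.1].

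### 3.2 Variables that enter linearly

Brackets are read off on the cotangent bundle, which has dimension $2n$. Applying (1.2) there would double the exponent of $q$. We avoid this by keeping track of the fact that the cotangent variables enter linearly.

**Definition 3.2 (Fibrewise linear field).** A vector field on $\mathbb C^n_x\times\mathbb C^\ell_y$ is *fibrewise linear of degree $q$* if it has the form
$$
a(x)\cdot\partial_x+(B(x)y)\cdot\partial_y ,
$$
where the entries of the vector $a$ are polynomials of degree at most $q$, and those of the matrix $B$ are polynomials of degree at most $q-1$. We allow $\ell=0$.

For $p\ge1$ and $d=n+\ell$, put
$$
\beta(n,\ell,p,q)=d^2(d+1)^2\,2^d\binom dn\bigl(p+d(q-1)\bigr)^n .
\tag{3.2}
$$

**Proposition 3.3 (Multiplicity under a control of low degree).** *Let the fields be fibrewise linear of degree $q$, with any base point. Let $f$ be a polynomial of degree at most $p$ in $x$ and at most $1$ in $y$. Let $u\in\mathcal P_{d-1}$. If $f\circ\gamma_u$ does not vanish identically near $t=0$, then its order of vanishing there is at most $\beta(n,\ell,p,q)$.*

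Bounding the numbers $\nu_{k,s}$ by intersection theory is Binyamini's method [Bin16]. We carry out a multihomogeneous version of it.

## 4 Bounds for a family of vector fields

### 4.1 The order of vanishing (Problem B)

**Theorem 4.1.** *Let $X_1,\dots,X_m$ be fibrewise linear of degree $q$ on $\mathbb C^n\times\mathbb C^\ell$. Let $f$ be a polynomial of degree at most $p$ in $x$ and at most $1$ in $y$. At every point, the order of $f$ is either infinite or at most $\beta(n,\ell,p,q)$.*

*In particular, for vector fields of degree at most $q$ and a polynomial of degree at most $p$ on $\mathbb K^n$, a finite order satisfies*
$$
\operatorname{ord}_xf\le n^2(n+1)^2\,2^n\bigl(p+n(q-1)\bigr)^n .
\tag{4.1}
$$

The bound does not depend on $m$, and it has the same form as the bound (1.2) for a single field.

### 4.2 The degree of nonholonomy (Problem A)

**Theorem 4.2.** *Let $X_1,\dots,X_m$ be polynomial vector fields of degree at most $q$ on $\mathbb K^n$. At every point $x$,*
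$$
N(x)\le(2n+1)^4\,16^n\bigl(q+2n(q-1)\bigr)^n .
$$
*In particular $N(x)\le(Cnq)^n$ with $C=4000$.*

The theorem does not assume that the family is bracket generating, or that $x$ is a regular point.

**Proposition 4.3 (Lower bound).** *For $n\ge2$, the fields*
$$
X_0=\partial_1+x_1^q\,\partial_2+\dots+x_{n-1}^q\,\partial_n,\qquad Y_i=x_n^q\,\partial_i\quad(1\le i\le n)
$$
*are bracket generating at the origin, with $N(0)=1+q+\dots+q^n$.*

These two statements give (1.1), and hence
$$
\log N(n,q)=n\log q+O(n\log n)
$$
uniformly in $q$. In particular $N(n,q)=q^{\Theta(n)}$ whenever $q\ge n^c$ for a fixed $c>0$. The earlier bounds gave this conclusion only for $q$ exponentially large in $n$.

### 4.3 Steering by polynomial controls (Problem C)

Here the fields are real. We write $\operatorname{dist}$ for the sub-Riemannian distance, that is, the infimum of $\int_0^1|u|\,dt$ over the controls that join two given points.

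**Theorem 4.4.** *Let $X_1,\dots,X_m$ be smooth vector fields on an $n$-manifold, bracket generating at $x_0$. There are a neighbourhood of $x_0$ and a constant $K$ with the following property. Every $x$ in the neighbourhood is the endpoint of a control $u\in\mathcal P_{2n-1}$ with*
$$
\max_{[0,1]}|u|\le K\operatorname{dist}(x_0,x).
$$
*In a Carnot group of dimension $n$, with the fields a left-invariant basis of the first layer, $E_{2n-1}$ is onto the whole group.*

**Remark.** The constant $K$ depends on the system, but the degree does not. By Sard's theorem, the image of $E_r$ can have interior only if $m(r+1)\ge n$. So for fixed $m$ the degree must grow linearly in $n$.

## 5 Generalization to Noetherian coefficients

Many systems in robotics have trigonometric coefficients. These are covered by the following notion, used in [Gab99]. Analytic germs $f_1,\dots,f_\kappa$ on $\mathbb K^n$ form a *Noetherian chain* of degree $\alpha\ge1$ if
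$$
\frac{\partial f_a}{\partial x_j}=g_{aj}(x,f_1,\dots,f_\kappa)
$$
for polynomials $g_{aj}$ of degree at most $\alpha$.

**Corollary 5.1.** *Suppose that the coefficients of $X_1,\dots,X_m$ are polynomials of degree at most $q$ in $(x,f_1,\dots,f_\kappa)$. Then, with $C$ as in Theorem 4.2,*
$$
N(x)\le\bigl(C(n+\kappa)(q+\alpha)\bigr)^{n+\kappa}.
$$

For bracket-generating families, the bound in [Gab99, Theorem 7] has exponent $2(n+\kappa)$ and contains an additional factor of about $2^{2n(n+\kappa)}$.

## 6 Applications

### 6.1 The rank condition and its exponents (Problem A)

Let $N_*$ be the bound of Theorem 4.2, and consider real polynomial fields of degree at most $q$. They satisfy Hörmander's condition at $x$ if and only if $\dim L^{N_*}(x)=n$. When they do, the ball-box theorem [Bel96] and the estimate of Rothschild and Stein [RS76] give, near $x$,
$$
\operatorname{dist}(a,b)\le K|a-b|^{1/N_*},\qquad
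\|\varphi\|_{H^{1/N_*}}\le K\Bigl(\|\varphi\|_{L^2}+\sum_i\|X_i\varphi\|_{L^2}\Bigr).
$$
Here $\varphi$ is a smooth function supported near $x$, and $K$ depends on the fields. Both exponents are therefore at least $(Cnq)^{-n}$.

### 6.2 Distinguishing two states (Problem B)

Let $h$ be a polynomial output of degree at most $p$. The classical criterion for two states $a,b$ to be indistinguishable is that $X_wh(a)=X_wh(b)$ for every word $w$; a drift is counted as one of the fields [HK77]. Apply (4.1) to the doubled fields on $\mathbb K^{2n}$ and to the function $h(x)-h(x')$. It follows that only words of length at most
$$
4n^2(2n+1)^2\,4^n\bigl(p+2n(q-1)\bigr)^{2n}
$$
need to be checked.

## 7 Discussion and further work

We have shown that passing from one vector field to a non-commuting family, and from functions to brackets, costs only a factor $2^{O(n)}$ in the known multiplicity bounds. We have not determined $N(n,q)$: it remains open whether $N(n,q)\le(Cq)^n$.

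That question contains the corresponding one for a single field. Suppose that $P$ has multiplicity $\mu$ along a nonsingular trajectory of $\xi$. The two fields $\xi$ and $P\,\partial_{n+1}$ on $\mathbb K^{n+1}$ then have degree of nonholonomy $\mu+1$, because
$$
\operatorname{ad}_\xi^k(P\,\partial_{n+1})=(\xi^kP)\,\partial_{n+1}.
$$
So removing the factor $n^n$ from Theorem 4.2 would also remove it from (1.2) in the case $p=q$.

We also do not know the best constant in Theorem 4.4. For two vector fields, the degree needed in the worst case lies between $n/2-1$ and $2n-1$.

## References

[Bel96] A. Bellaïche, The tangent space in sub-Riemannian geometry, in *Sub-Riemannian Geometry*, Progr. Math. 144, Birkhäuser, 1996, 1–78.

[Bin16] G. Binyamini, Multiplicity estimates: a Morse-theoretic approach, *Duke Math. J.* 165 (2016), 95–128. arXiv:1406.1858.

[Cle24] L. Clemente, Weighted basic parallel processes and combinatorial enumeration, 2024. arXiv:2407.03638.

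[Cor92] J.-M. Coron, Global asymptotic stabilization for controllable systems without drift, *Math. Control Signals Systems* 5 (1992), 295–312.

[Ful98] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[Gab95] A. Gabrielov, Multiplicities of zeroes of polynomials on trajectories of polynomial vector fields and bounds on degree of nonholonomy, *Math. Res. Lett.* 2 (1995), 437–451.

[Gab99] A. Gabrielov, Multiplicity of a zero of an analytic function on a trajectory of a vector field, in *The Arnoldfest*, Fields Inst. Commun. 24, AMS, 1999, 191–200. arXiv:math/9702229.

[GJR98] A. Gabrielov, F. Jean, J.-J. Risler, Multiplicity of polynomials on trajectories of polynomial vector fields in $\mathbb C^3$, *Banach Center Publ.* 44 (1998), 109–121.

[GS90] K. Grasse, H. Sussmann, Global controllability by nice controls, in *Nonlinear Controllability and Optimal Control*, Dekker, 1990, 33–79.

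[HK77] R. Hermann, A. Krener, Nonlinear controllability and observability, *IEEE Trans. Automat. Control* 22 (1977), 728–740.

[Jea14] F. Jean, *Control of Nonholonomic Systems: from Sub-Riemannian Geometry to Motion Planning*, Springer, 2014.

[Kre74] A. Krener, A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems, *SIAM J. Control* 12 (1974), 43–52.

[LRT24] A. Lerario, L. Rizzi, D. Tiberio, Sard properties for polynomial maps in infinite dimension, 2024. arXiv:2407.02296.

[MS87] A. Morgan, A. Sommese, A homotopy for solving general polynomial systems that respects $m$-homogeneous structures, *Appl. Math. Comput.* 24 (1987), 101–113.

[NY99] D. Novikov, S. Yakovenko, Trajectories of polynomial vector fields and ascending chains of polynomial ideals, *Ann. Inst. Fourier* 49 (1999), 563–609.

[Ris96] J.-J. Risler, A bound for the degree of nonholonomy in the plane, *Theoret. Comput. Sci.* 157 (1996), 129–136.

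[RS76] L. Rothschild, E. Stein, Hypoelliptic differential operators and nilpotent groups, *Acta Math.* 137 (1976), 247–320.

[Son92] E. Sontag, Universal nonsingular controls, *Systems Control Lett.* 19 (1992), 221–224.

[Son95] E. Sontag, Control of systems without drift via generic loops, *IEEE Trans. Automat. Control* 40 (1995), 1210–1219.

[Sus79] H. Sussmann, Single-input observability of continuous-time systems, *Math. Systems Theory* 12 (1979), 371–393.

## Appendix A Proofs

### A.1 The dimension count

**Proof of Lemma 2.3.** For $j=1$, formula (2.1) is the chain rule. Differentiating its first sum gives
$$
\sum_iu_i^{(j)}X_ig+\sum_{i,k}u_i^{(j-1)}u_k\,X_kX_ig .
$$
Differentiating its second sum gives terms with $2\le|w|\le j+1$, whose coefficients involve only $u,\dots,u^{(j-1)}$. This proves (2.1) by induction. If $j<\operatorname{ord}_{x_0}g$, every term on the right vanishes at $t=0$. ∎

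**Proof of Proposition 2.4.** Write $S=E_r(W)$ and $\rho=\dim S$. Suppose that some $X_i$ is not tangent to $S$ at $x\in S$. There is then a function $g$, defined near $x$ and vanishing on $S$, such that
$$
a=\bigl(X_1g(x),\dots,X_mg(x)\bigr)\ne0 .
$$
Since $E_r:W\to S$ is a surjective submersion, the fibre $F=\{u\in W:E_r(u)=x\}$ is a nonempty submanifold of $\mathcal P_r$ of codimension $\rho$.

Let $u\in F$. For $0<T\le1$ put $u_T(t)=T\,u(Tt)$. Then $u_T\in\mathcal P_r$ and $E_r(u_T)=\gamma_u(T)$. For $T$ close to $1$ we have $u_T\in W$, so $\gamma_u(T)\in S$ and $g(\gamma_u(T))=0$. Hence all derivatives of $g\circ\gamma_u$ vanish at $t=1$.

Because $\gamma_u(1)=x$, formula (2.1) shows that $u$ satisfies
$$
G_j(u):=\sum_{i=1}^m a_i\,u_i^{(j-1)}(1)+R_j\bigl(u(1),\dots,u^{(j-2)}(1)\bigr)=0,\qquad j=1,\dots,r+1 .
$$
Here $R_1=0$, and each $R_j$ is a polynomial whose coefficients depend only on the numbers $X_wg(x)$. In particular the $G_j$ are fixed polynomial functions on $\mathcal P_r$, the same for all $u\in F$.

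The vectors $u(1),u'(1),\dots,u^{(r)}(1)$ form a system of linear coordinates on $\mathcal P_r$. Choose $i$ with $a_i\ne0$. The Jacobian of $(G_1,\dots,G_{r+1})$ with respect to $u_i(1),\dots,u_i^{(r)}(1)$ is triangular, with all diagonal entries equal to $a_i$. The common zero set of the $G_j$ is therefore a submanifold of codimension $r+1$. It contains $F$, so $\rho\ge r+1$.

If $r\ge n-1$, this forces $\rho=n$. Then $S$ is open and every field is tangent to it, which contradicts the assumption. ∎

**Proof of Corollary 2.5.** (1) Suppose that $f\circ\gamma_u$ vanishes identically near $t=0$ for every $u\in\mathcal P_{n-1}$. Let $\mathcal B$ be a ball about $0$ in $\mathcal P_{n-1}$, so small that its trajectories remain in the domain of $f$ for $t\in[0,1]$. Each $f\circ\gamma_u$ is analytic in $t$, so $f\circ E_{n-1}=0$ on $\mathcal B$.

Let $u_0\in\mathcal B$ be a control at which a sheet $S=E_{n-1}(W)$ exists, with $W\subset\mathcal B$. Then $f$ vanishes on $S$. By Proposition 2.4 all the fields are tangent to $S$, so every $X_wf$ vanishes on $S$. In particular $X_wf(E_{n-1}(u_0))=0$.

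Such controls $u_0$ are dense in $\mathcal B$. Letting $u_0\to0$ gives $X_wf(x_0)=0$ for every $w$, contrary to the hypothesis.

(2) Let $S$ be a sheet of degree $n-1$. The fields are tangent to $S$, and hence so are their brackets. Thus $\dim S=n$. So $E_{n-1}$ is a submersion at every control where a sheet exists, and these controls form an open dense set. ∎

### A.2 The multiplicity estimate

We use the multihomogeneous Bézout inequality ([MS87]; see also [Ful98, Chapters 8 and 12]). Divide the coordinates of $\mathbb C^e$ into groups of sizes $e_1,\dots,e_h$. Consider $e$ polynomials, of which the $i$-th has degree at most $d_{ij}$ in the $j$-th group. Then the number of their isolated common zeros, counted with multiplicity, is at most the coefficient of $\theta_1^{e_1}\cdots\theta_h^{e_h}$ in
$$
\prod_{i=1}^e\Bigl(\sum_{j=1}^hd_{ij}\theta_j\Bigr).
$$

**Proof of Proposition 3.3.** Let $\mu$ be the order of vanishing. We may assume $\mu\ge1$. Put $M=d+1$, and consider on $\mathbb C^M$, with coordinates $z=(x,y,t)$, the field
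$$
\xi=\partial_t+\sum_{i=1}^mu_i(t)X_i .
$$
Its trajectory through $z_0=(\gamma_u(0),0)$ is $t\mapsto(\gamma_u(t),t)$. So Theorem 3.1 applies with $P=f$.

*Degrees.* Applying $\xi$ to a polynomial raises its degree in $x$ by at most $q-1$. It does not raise the degree in $y$, and it raises the degree in $t$ by at most $d-1$. The perturbation $P_\varepsilon-f$ is a polynomial in $t$ alone, of degree at most $d$, and so are its derivatives along $\xi$. Hence for $0\le j\le d$ the polynomial $\xi^jP_\varepsilon$ has degrees at most
$$
(D,\,1,\,d^2)\ \text{ in }\ (x,\,y,\,t),\qquad D=p+d(q-1).
\tag{A.1}
$$
The functions $l_j$ satisfy (A.1) as well, and so do the first partial derivatives of all these polynomials.

Put $H=D\theta_1+\theta_2+d^2\theta_3$, omitting $\theta_2$ if $\ell=0$. The coefficient of $\theta_1^n\theta_2^\ell\theta_3$ in $H^M$ is
$$
\Lambda=\frac{M!}{n!\,\ell!}\,D^nd^2=(d+1)\binom dn D^nd^2 .
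$$

*Counting.* Fix a sufficiently small $\varepsilon\ne0$. We claim that
$$
\nu_{k,s}\le\binom Ms\Lambda\qquad(1\le k\le s\le M).
\tag{A.2}
$$
For $s=M$, the number $\nu_{k,M}$ counts isolated zeros of $M$ polynomials that satisfy (A.1). So (A.2) is the Bézout inequality.

Let $s<M$. Write $Q_1,\dots,Q_s$ for the functions in (3.1), and put $l=l_{s-k+1}$. Consider the Lagrange system in the unknowns $(z,\lambda)\in\mathbb C^M\times\mathbb C^s$:
$$
Q_1=\dots=Q_s=0,\qquad dl=\sum_{a=1}^s\lambda_a\,dQ_a .
\tag{A.3}
$$
At a critical point counted by $\nu_{k,s}$, the differentials $dQ_a$ are independent. We can therefore complete $Q_1,\dots,Q_s$ to local coordinates $\zeta_1,\dots,\zeta_M$. In these coordinates (A.3) reads
$$
\zeta_a=0,\quad\lambda_a=\frac{\partial l}{\partial\zeta_a}\quad(a\le s),\qquad\frac{\partial l}{\partial\zeta_b}=0\quad(b>s).
$$
Thus the critical point gives an isolated solution of (A.3), and the two multiplicities are equal.

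All $s+M$ equations of (A.3) satisfy (A.1). The first $s$ do not involve $\lambda$, and the other $M$ have degree at most one in $\lambda$. By the Bézout inequality, $\nu_{k,s}$ is at most the coefficient of $\theta_1^n\theta_2^\ell\theta_3\theta_4^s$ in $H^s(H+\theta_4)^M$. The coefficient of $\theta_4^s$ in this product is $\binom MsH^M$, which proves (A.2).

*Summation.* For each $s$ there are $s$ values of $k$. Theorem 3.1 and (A.2) give
$$
\mu\le\Lambda\sum_{s=1}^Ms\binom Ms=(d+1)\,2^d\,\Lambda=\beta(n,\ell,p,q).\qquad∎
$$

### A.3 Orders and brackets

**Proof of Theorem 4.1.** Suppose that $f$ has finite order at a point, and take that point as the base point. Apply Corollary 2.5(1) in dimension $d=n+\ell$. It gives $u\in\mathcal P_{d-1}$ such that $f\circ\gamma_u$ does not vanish identically near $t=0$.

By Lemma 2.3, the order of $f$ is at most the order of vanishing of $f\circ\gamma_u$. By Proposition 3.3, the latter is at most $\beta(n,\ell,p,q)$.

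The bound (4.1) is the case $\ell=0$. Real data may be regarded as complex data without changing any $X_wf(x)$. ∎

**Proof of Theorem 4.2.** Complexification does not change the dimensions of the spaces $L^k(x)$, so we assume $\mathbb K=\mathbb C$. Fix a point $x_0$ and put $N=N(x_0)$. We may assume $N\ge2$.

For vector fields $X,Y$ on $\mathbb C^n$, define on $\mathbb C^n\times\mathbb C^n$
$$
\widetilde X=X(x)\cdot\partial_x-\bigl(DX(x)^{\mathsf T}y\bigr)\cdot\partial_y,\qquad h_Y(x,y)=y^{\mathsf T}Y(x).
$$
Then
$$
\widetilde Xh_Y=y^{\mathsf T}(DY\,X-DX\,Y)=h_{[X,Y]} .
\tag{A.4}
$$
The lifts $\widetilde X_i$ are fibrewise linear of degree $q$. Each $h_{X_j}$ has degree at most $q$ in $x$ and at most $1$ in $y$.

Choose $y_0$ that annihilates $L^{N-1}(x_0)$ but not $L^N(x_0)$. By (A.4), the value $\widetilde X_wh_{X_j}(x_0,y_0)$ is the pairing of $y_0$ with a bracket of length $|w|+1$ at $x_0$. Every bracket in Definition 2.1 occurs in this way. So these values vanish for $|w|\le N-2$, and one of them with $|w|=N-1$ does not.

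Hence some $h_{X_j}$ has order exactly $N-1$ at $(x_0,y_0)$ with respect to the lifts. Theorem 4.1, with $\ell=n$ and $p=q$, gives
$$
N\le1+4n^2(2n+1)^2\,4^n\binom{2n}{n}\bigl(q+2n(q-1)\bigr)^n .
$$
The stated bound follows from $\binom{2n}n\le4^n$ and $4n^2+1\le(2n+1)^2$.

Finally, $(2n+1)^4\le81^n$ and $16(q+2n(q-1))\le48nq$, and $81\cdot48<4000$. ∎

**Proof of Proposition 4.3.** Give $x_i$ the weight $\omega_i$ and $\partial_i$ the weight $-\omega_i$, where $\omega_1=1$ and $\omega_{i+1}=q\omega_i+1$. Then $X_0$ is homogeneous of weight $-1$. Each $Y_i$ is homogeneous of weight
$$
q\omega_n-\omega_i\ge(q-1)\omega_n\ge0 .
$$
A bracket of length $k$ that contains some $Y_i$ therefore has weight at least $(q-1)\omega_n-(k-1)$. Its value at $0$ can have a $\partial_n$-component only if its weight is $-\omega_n$, which requires $k\ge q\omega_n+1$. The only nonzero bracket without any $Y_i$ is $X_0$, and $X_0(0)=\partial_1$. So $\partial_n\notin L^{q\omega_n}(0)$.

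Along the trajectory of $X_0$ from the origin, $x_n=c\,t^{\omega_n}$ with $c>0$. Thus $X_0^j(x_n^q)$ vanishes at $0$ for $j<q\omega_n$, and does not vanish for $j=q\omega_n$. By the Leibniz rule, $\operatorname{ad}_{X_0}^{\,q\omega_n}Y_i(0)$ is a nonzero multiple of $\partial_i$, for every $i$.

Hence the family is bracket generating at $0$, and $N(0)=q\omega_n+1=1+q+\dots+q^n$. ∎

**Proof of Corollary 5.1.** Write $X_i=\sum_jA_{ij}(x,f(x))\,\partial_{x_j}$, where $f=(f_1,\dots,f_\kappa)$. The fields
$$
\overline X_i=\sum_jA_{ij}(x,z)\Bigl(\partial_{x_j}+\sum_ag_{aj}(x,z)\,\partial_{z_a}\Bigr)
$$
on $\mathbb K^{n+\kappa}$ are polynomial of degree at most $q+\alpha$. They are tangent to the graph $z=f(x)$, and on it they correspond to the $X_i$ under the projection to $x$. The same is then true of their brackets.

So the degree of nonholonomy of the $X_i$ at $x$ equals that of the $\overline X_i$ at $(x,f(x))$, and Theorem 4.2 applies. ∎

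### A.4 Steering

We first construct a regular loop of low degree. Obtaining a loop by retracing a nonsingular trajectory is a device of Coron and Sontag [Cor92, Son95]. Here the retracing is polynomial, and the variations must have low degree as well.

**Lemma A.1 (A regular loop of degree $2n-1$).** *Let the fields be real analytic and bracket generating at $x_0$. Then there is $u_*\in\mathcal U_{2n-1}$ such that $E_{2n-1}(u_*)=x_0$ and $dE_{2n-1}(u_*)$ is onto.*

**Proof.** Shrink the manifold so that the fields are bracket generating everywhere. By Corollary 2.5(2), there is $v\in\mathcal U_{n-1}$ such that $dE_{n-1}(v)$ is onto.

Let $\Phi_\sigma$, for $0\le\sigma\le1$, be the flow from time $0$ of the time-dependent field $\sum_iv_i(\sigma)X_i$, defined near $x_0$. Let $\mathcal T$ be the tangent space at $x_0$. Define linear maps $\phi(\sigma):\mathbb R^m\to\mathcal T$ by
$$
\phi(\sigma)e_i=(D_{x_0}\Phi_\sigma)^{-1}X_i(\gamma_v(\sigma)).
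$$
They depend analytically on $\sigma\in[0,1]$. The first variation formula reads
$$
dE_{n-1}(v)\,\eta=D_{x_0}\Phi_1\int_0^1\phi(\sigma)\eta(\sigma)\,d\sigma .
$$
Since this map is onto, no nonzero covector $\lambda$ satisfies $\lambda\phi\equiv0$.

*The loop.* For $0<T<1$ put
$$
s(t)=4Tt(1-t),\qquad u(t)=s'(t)\,v(s(t)).
$$
Then $u\in\mathcal P_{2n-1}$, and the flow of $u$ at time $t$ is $\Phi_{s(t)}$. Since $s(1)=0$,
$$
E_{2n-1}(u)=x_0,\qquad dE_{2n-1}(u)\,\eta=\int_0^1\phi(s(t))\,\eta(t)\,dt .
$$
Take $\eta(t)=(1-2t)^{2j}e_i$ with $0\le j\le n-1$. We have $T-s(t)=T(1-2t)^2$. Substituting $\sigma=s(t)$ on each half of $[0,1]$ gives
$$
dE_{2n-1}(u)\,\eta=\frac1{2T^{\,j+1/2}}\int_0^T(T-\sigma)^{j-1/2}\,\phi(\sigma)e_i\,d\sigma .
\tag{A.5}
$$
Now define
$$
\psi(T)=\int_0^T(T-\sigma)^{n-3/2}\phi(\sigma)\,d\sigma=T^{\,n-1/2}\int_0^1(1-\tau)^{n-3/2}\phi(T\tau)\,d\tau .
$$
This function is analytic on $(0,1)$. The vector (A.5) is a nonzero multiple of $\psi^{(n-1-j)}(T)e_i$. So the image of $dE_{2n-1}(u)$ contains $\mathcal V_{n-1}(T)$, where $\mathcal V_k(T)$ denotes the sum of the images of $\psi(T),\dots,\psi^{(k)}(T)$.

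*Choice of $T$.* Let $\lambda\ne0$ be a covector. For some $i$, the Taylor series of $\lambda\phi(\sigma)e_i$ at $0$ has a leading term $c\,\sigma^b$ with $c\ne0$. As $T\to0$,
$$
\lambda\psi(T)e_i\sim c\,T^{\,b+n-1/2}\int_0^1(1-\tau)^{n-3/2}\tau^b\,d\tau .
$$
The integral is positive. By analyticity, $\lambda\psi$ does not vanish identically on any subinterval of $(0,1)$.

Choose a subinterval $I$ on which $\mathcal V_0,\dots,\mathcal V_{n-1}$ all have constant dimension. By the preceding paragraph, $\dim\mathcal V_0\ge1$ on $I$.

Suppose that $\mathcal V_k=\mathcal V_{k+1}$ on $I$ for some $k\le n-2$. Then $\mathcal V_k(T)$ is spanned by vector functions whose derivatives lie in $\mathcal V_k(T)$, so it does not depend on $T\in I$. It contains the image of $\psi(T)$ for every $T\in I$, and hence it equals $\mathcal T$.

The dimensions of the $\mathcal V_k$ therefore increase strictly until they reach $n$. So $\mathcal V_{n-1}(T)=\mathcal T$ for $T\in I$, and we take for $u_*$ the control $u$ that belongs to any such $T$. ∎

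**Proof of Theorem 4.4.** We use the following standard facts on privileged coordinates ([Bel96]; [Jea14, Chapter 2]). There are coordinates centred at $x_0$ and positive integer weights $\omega_j$, with dilations
$$
\delta_\varepsilon x=(\varepsilon^{\omega_1}x_1,\dots,\varepsilon^{\omega_n}x_n),
$$
such that:

- As $\varepsilon\to0$, the fields $X_i^\varepsilon=\varepsilon\,(\delta_{1/\varepsilon})_*X_i$ converge in $C^\infty_{\mathrm{loc}}(\mathbb R^n)$ to polynomial fields $\widehat X_i$ that are bracket generating at $0$.
- Near $x_0$, the quantity $\|x\|=\sum_j|x_j|^{1/\omega_j}$ is comparable to $\operatorname{dist}(x_0,x)$.

Let $\widehat E$ and $E^\varepsilon$ be the endpoint maps in degree $2n-1$ of the fields $\widehat X_i$ and $X_i^\varepsilon$. Then
$$
E^\varepsilon(u)=\delta_{1/\varepsilon}E_{2n-1}(\varepsilon u).
$$
Lemma A.1 gives a control $u_*$ with $\widehat E(u_*)=0$ and $d\widehat E(u_*)$ onto. By continuous dependence of solutions of differential equations, $E^\varepsilon\to\widehat E$ in $C^1$ on a small closed ball $\mathcal B$ about $u_*$.

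Restrict these maps to an $n$-dimensional affine subspace through $u_*$ on which $d\widehat E(u_*)$ is invertible. The inverse function theorem, applied uniformly in $\varepsilon$, gives $c,\varepsilon_0>0$ such that
$$
E^\varepsilon(\mathcal B)\supset\{\|x\|\le c\}\qquad(0<\varepsilon\le\varepsilon_0).
$$
Equivalently, $E_{2n-1}(\varepsilon\mathcal B)\supset\{\|x\|\le c\varepsilon\}$.

Given $x$ with $0<\|x\|\le c\varepsilon_0$, take $\varepsilon=\|x\|/c$. Then $x$ is the endpoint of a control in $\varepsilon\mathcal B$. Its maximum on $[0,1]$ is at most a constant times $\|x\|$, and hence at most $K\operatorname{dist}(x_0,x)$. The point $x_0$ itself is reached by $u=0$.

In a Carnot group, take $x_0$ to be the identity. Then $E_{2n-1}(\varepsilon u)=\delta_\varepsilon E_{2n-1}(u)$ for all $\varepsilon>0$, where $\delta_\varepsilon$ now denotes the dilations of the group. The image of $E_{2n-1}$ is thus invariant under dilations and contains a neighbourhood of the identity, so it is the whole group. ∎
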